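# Higson Compactifications and Finite Coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dranishnikov, Ferry and Weinberger derived the Novikov conjecture from the mod 2 acyclicity of the Higson compactification of $E\Gamma$, and proved mod $p$ acyclicity for groups of finite asymptotic dimension. We show that acyclicity fails in general. For the universal cover of a certain closed aspherical 4-manifold, the Higson compactification has nonzero mod $p$ cohomology for every prime $p$ and in every degree $k\ge2$. On the positive side, we extend the acyclicity theorem to groups with finite $B\Gamma$ and weak finite decomposition complexity, by showing that $\operatorname{asdim}\Gamma$ is either infinite or at most $\dim B\Gamma+1$.

## §1 Introduction

One route to the Novikov conjecture for a group $\Gamma$ is to find an acyclic equivariant compactification of $E\Gamma$ in which bounded sets become small at infinity. The Higson compactification has all of these properties except possibly acyclicity [Ro]. Keesling [Ke] and Dranishnikov–Ferry [DF] found nonzero cohomology already for Euclidean spaces, but their classes are divisible. Dranishnikov, Ferry and Weinberger [DFW] therefore passed to finite coefficients. For $B\Gamma$ finite, they proved that mod 2 acyclicity implies the Novikov conjecture at the prime 2, and that mod $p$ acyclicity holds for all $p$ when $\operatorname{asdim}\Gamma<\infty$.

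This leaves the question of whether the hypothesis on asymptotic dimension can be dropped. A positive answer would give the Novikov conjecture for every group with finite $B\Gamma$. Dranishnikov and Keesling [DK] restated this hope in 2022, in the form that the reduced integral cohomology groups should be rational vector spaces, and they treated degree one. We show that the answer is negative in all remaining degrees. Throughout, $\bar X$ is the Higson compactification, $\check H$ is Čech cohomology, and $\mathbf Z_p=\mathbf Z/p\mathbf Z$.

**Theorem 1.** *For every $n\ge4$ there is a closed aspherical $n$-manifold whose universal cover $X$ has the following properties.*

1. *$\check H^k(\bar X;\mathbf Z_p)$ is uncountable for every prime $p$ and every $k\ge2$.*
2. *$\check H^3(\bar X;G)\neq0$ for every nonzero abelian group $G$.*

*There is also a finite aspherical 2-complex whose universal cover has these properties.*

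The ranges are optimal. In degree one the mod $p$ cohomology always vanishes [DK]. Fundamental groups of finite graphs and of closed manifolds of dimension at most 3 have finite asymptotic dimension (see [MS]), so [DFW] applies to them.

Theorem 1 refutes a sufficient condition for the Novikov conjecture, and says nothing against the conjecture itself. It does not use the recent counterexample [Op] to the coarse Novikov conjecture, which is a disjoint union of finite graphs.

Although the hypothesis of [DFW] cannot be dropped, it can be weakened.

**Theorem 2.** *If $B\Gamma$ is a finite complex and $\Gamma$ has weak finite decomposition complexity in the sense of [GTY], then $\overline{E\Gamma}$ is mod $p$ acyclic for every $p$.*

For arbitrary groups this condition is much weaker than finite asymptotic dimension. Theorem 2 holds because the two become equivalent when $B\Gamma$ is finite.

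**Theorem 3.** *Let $B\Gamma$ be a finite complex of dimension $n\geq 1$. If $\Gamma$ has weak finite decomposition complexity, in particular if $\operatorname{asdim}\Gamma<\infty$, then $\operatorname{asdim}\Gamma\le n+1$. If in addition the $\ell^2$-Betti number $b_n^{(2)}(\Gamma)$ vanishes, then $\operatorname{asdim}\Gamma\le n$.*

Consequently the fundamental group of a closed aspherical $n$-manifold has asymptotic dimension $n$ or $\infty$. This answers a question of Dranishnikov recorded in [Sa, §1]. The last assertion of Theorem 3 uses the recent proof of the Komlós conjecture [GFL], [KL]. We do not know whether it holds without the assumption on $b_n^{(2)}$.

We briefly describe the classes in Theorem 1. A continuous map from a proper metric space $X$ to a compact metric space extends over $\bar X$ exactly when it has *decaying variation*, that is, when for each $r$ the diameter of the image of $B_r(x)$ tends to $0$ as $x\to\infty$.

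A theorem of Weingram [We] yields maps from cubes of growing dimension to $S^3$ that are not uniformly trivial in mod $p$ cohomology. The connection between loop spaces and Stone–Čech compactifications behind this goes back to [CS] and [CW], and a rational form of the obstruction appears in [DG, §1]. A finite-dimensional $E\Gamma$ cannot coarsely contain large cubes of every dimension. It can, however, contain graphs lying over cubes with expanders as fibers. By the concentration phenomenon used by Gromov [G], a function with decaying variation can be averaged over these fibers, so the graphs serve as well as the cubes. Degree two requires a separate construction.

Section 2 contains the homotopy theory and Section 3 constructs the group. Sections 4 and 5 prove Theorem 1. Section 6, which is independent of the others, proves Theorems 2 and 3.

## §2 An obstruction from loop spaces

Let $A$ be a connected finite simplicial complex, and let $K$ be its suspension, based at a pole $*$. Put $I=[0,1]$. Define $\lambda:A\times I\to K$ so that the loop $\lambda(a,\cdot)$ runs up the meridian through $a$ and returns along a fixed meridian. Concatenating $j$ such loops gives
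$$G_j:(A^j\times I,A^j\times\partial I)\to(K,*).$$
For a class $x$ of positive degree on $A$, let $\sigma x$ be its suspension and put $x^{(j)}=\sum_i \mathrm{pr}_i^*x\in H^*(A^j)$. Then
$$G_j^*\sigma x=x^{(j)}\times[I].\tag{2.1}$$

Fix a prime power $p^e$. Suppose that $\dim A=2m\ge2$. We call $w\in H^{2m}(A;\mathbf Z)$ *detected* if $\langle w,a\rangle\not\equiv0\pmod{p^e}$ for some $a\in H_{2m}(A;\mathbf Z)$. The next lemma is a form of Weingram's theorem.

**Lemma 2.1.** *Let $w$ be detected, let $Q$ be a finite complex, and let $u\in H^{2m}(Q;\mathbf Z_{p^e})$. For some $j$ there is no map $f:A^j\to Q$ with $f^*u=w^{(j)}\bmod p^e$.*

*Proof.* Take a model of $K(\mathbf Z_{p^e},2m)$ with finite skeleta. The map classifying $u$ lands in an $s$-skeleton with $s>2m$. Add to this skeleton $(s+1)$-cells of the model whose boundaries form a basis of the rational $s$-cycles. Replacing $Q$ by the result, we may assume that $Q$ is simply connected and that $\tilde H_*(Q;\mathbf Z)$ is finite, of exponent $D_0$.

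Pull back the fibration
$$K(\mathbf Z,2m)\xrightarrow{\ p^e\ }K(\mathbf Z,2m)\longrightarrow K(\mathbf Z_{p^e},2m)$$
to obtain $T\to Q'\to Q$. The total space carries a class $y\in H^{2m}(Q';\mathbf Z)$ whose restriction to $T$ is divisible by $p^e$. In the homology Serre spectral sequence, every column except the zeroth is killed by $D_0$, and the columns beyond $\dim Q$ vanish. Hence $D=D_0^{\dim Q}$ multiplies $H_*(Q')$ into the image of $H_*(T)$. It follows that $p^{ej}$ divides $D\langle y^j,b\rangle$ for all $b\in H_{2mj}(Q')$.

A map $f$ as in the statement lifts to $f':A^j\to Q'$ with $f'^*y=w^{(j)}$. We have
$$\langle (w^{(j)})^j,a\times\dots\times a\rangle=j!\,\langle w,a\rangle^j.$$
Since $p^e\nmid\langle w,a\rangle$, we conclude that $p^j$ divides $D\,j!$. For $j=p^l-1$, the exponent of $p$ in $j!$ is $j/(p-1)-l\le j-l$. So $p^l$ divides $D$, which fails for large $l$. ∎

We shall twice use the following remark. Let $E\subset K\times\mathbf R^t$ be a compact polyhedron, and put $E_0=E\cap(\{*\}\times\mathbf R^t)$. If $z\in H^k(K,*)$ pulls back to zero in $H^k(E)$, then
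$$z=\delta u\ \text{ in }H^k(E,E_0)\quad\text{for some }u\in H^{k-1}(E_0).\tag{2.2}$$

**Proposition 2.2.** *There are maps $g_j:(I^{N_j},0)\to(K,*)$, depending only on $A$, with the following property. If $w$ is detected and $z=\sigma w\bmod p^e$ vanishes on a compact polyhedron $E\subset K\times\mathbf R^t$, then some $g_j$ has no lift to $E$.*

*Proof.* Embed $A^j\times I$ as a subpolyhedron of a cube, with a point of $A^j\times\{0\}$ at the origin. The map $G_j$ is null-homotopic, being constant on a deformation retract. So it extends to a map $g_j$ on the cube.

A lift of $g_j$ restricts to a map $\ell:(A^j\times I,A^j\times\partial I)\to(E,E_0)$ with ends $\ell_0,\ell_1:A^j\to E_0$. By (2.1) and (2.2),
$$w^{(j)}\bmod p^e=\pm(\ell_1^*u-\ell_0^*u),$$
with a sign independent of $j$. If lifts exist for all $j$, this contradicts Lemma 2.1 for $Q=E_0\times E_0$. ∎

The class $z$ has odd degree. Steenrod operations will give the even degrees. For $p=2$, read $P^1$ as $Sq^2$.

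**Lemma 2.3.** *Let $e=1$ and let $k\ge4$ be even. There are a complex $A$, a detected class $w$, and $z'\in H^k(K;\mathbf Z_p)$ with $P^1\beta z'=\sigma w\bmod p$.*

*Proof.* Take the product of two lens spaces $S^{2p+1}/\mathbf Z_p$. Let $t_1,t_2$ be the degree one generators and put $u_i=\beta t_i$. The class $x=P^1\beta(t_1t_2)=u_1^pt_2-t_1u_2^p$ has degree $2p+1$, and
$$\beta x=u_1^pu_2-u_1u_2^p\ne0.$$
Choose an integral cochain $w_0$ lifting a cocycle for $x$. Choose an integral chain $b$ lifting a mod $p$ cycle on which $\beta x$ is nonzero. Then $a_0=\partial b/p$ is an integral cycle, and $\langle w_0,a_0\rangle=\langle\delta w_0/p,b\rangle\not\equiv0\pmod p$.

On the $(2p+1)$-skeleton $A_0$, the cochain $w_0$ is a cocycle. Let $A$ and $w$ be the $(k-3)$-fold suspensions of $A_0$ and $[w_0]$, and let $z'=\pm\sigma^{k-2}(t_1t_2)$. ∎

## §3 A group containing expanders over every graph

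Fix matrices $\xi_1,\dots,\xi_7$ that freely generate a subgroup of $SL_2(\mathbf Z)$. For a prime $q$, let $\Omega_q$ be the Cayley graph of $SL_2(\mathbf Z_q)$ with respect to $\xi_1,\xi_2$. By Bourgain and Gamburd [BG], for $q\ge q_0$ these graphs are connected and have a uniform spectral gap. Hence there is $C_0$ such that $\operatorname{diam}\Omega_q\le C_0\log q$ and the following Poincaré inequality holds.

**(3.1)** *If a function from the vertices of $\Omega_q$ to $\mathbf R^t$ changes by at most $\theta$ along each edge, then its mean square distance from its mean is at most $(C_0\theta)^2$.*

Let $W$ be a finite connected simple graph of degree at most 3. Orient its edges, and label them by $\xi_3,\dots,\xi_7$ so that adjacent edges have different labels. Define a graph $\Theta(W,q)$ as follows. Over each vertex $w$ of $W$ put a *fiber* $\{w\}\times\Omega_q$. Over each edge $w\to w'$ with label $\xi$, join $(w,g)$ to $(w',g\xi)$ for all $g$.

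This graph is connected, has degree at most 7, and has diameter at most $\operatorname{diam}W+C_0\log q$. A cycle in it spells a nontrivial reduced word that is the identity modulo $q$. Matrix entries grow at most exponentially with word length, so the girth is at least $c_0\log q$, with $c_0>0$ independent of $W$. Thus there is an integer $C_1$ such that, for each $W$ and all large $q$, the diameter is at most $C_1$ times the girth.

We use three known results.

**(a)** (Osajda [Os, Theorem 2.7 and Remark 2.8].) Let $\Theta_i$ be a recursive sequence of finite connected graphs of bounded degree, with girths $g_i$ satisfying $\operatorname{diam}\Theta_i\le C_1g_i$, $g_1\ge20$ and $g_{i+1}\ge g_i+10$. Then there is a recursive reduced labelling of the edges by a finite alphabet such that the label of a reduced path of length at least $g_i/10$ in $\Theta_i$ occurs on no other path in any of the graphs.

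**(b)** (Graphical small cancellation [Gr], [GS, Lemma 2.15]; see also [Os, §3].) For such a labelling, let $\Lambda$ be the group generated by the alphabet, with relators the labels of free bases of the groups $\pi_1(\Theta_i)$. This presentation is aspherical. Each $\Theta_i$ embeds isometrically, with convex image, in the Cayley graph of $\Lambda$.

**(c)** (Sapir [Sa, Theorem 1.1].) A finitely generated group with a recursive aspherical presentation embeds in a group with a finite aspherical presentation.

**Proposition 3.1.** *There are a group $\Gamma$ with a finite 2-dimensional $B\Gamma$, graphs $\Theta_i=\Theta(W_i,q_i)$, and maps $\iota_i$ from their vertex sets to $\Gamma$, such that:*

1. *There are a constant $L$ and a function $R$, independent of $i$, such that adjacent vertices have images at distance at most $L$, and $d(\iota_iu,\iota_iv)\le t$ implies $d(u,v)\le R(t)$.*
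2. *Every $W$ occurs among the $W_i$.*
3. *There is $c>0$ such that for every $r$ some $\Theta_i$, with $W_i$ a point, has girth greater than $10r$ and satisfies $d(\iota_iu,\iota_iv)\ge c\,d(u,v)$ whenever $d(u,v)\le r$.*

*Proof.* Statement (c) gives no bound on distortion. To obtain (3), we anticipate every possible set of distorted words. Similar uses of the Lovász Local Lemma appear in [Os, Lemma 2.2] and [RU].

Fix 2000 colors. Call a finite set $\mathcal F$ of nonempty words in the colors *sparse* if it has at most $2^l$ words of each length $l$. We claim that the edges of any finite graph of degree at most 7 can be colored so that no simple path spells a word of $\mathcal F$.

Color the edges at random. A directed simple path of length $l$ spells such a word with probability at most $1000^{-l}$. It shares an edge with at most $ll'6^{l'}$ directed simple paths of length $l'$. The Local Lemma applies with weights $12^{-l}$, because
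$$12^{-l}\prod_{l'\ge1}(1-12^{-l'})^{ll'6^{l'}}\ge12^{-l}\exp\Big(-2l\sum_{l'\geq 1}l'2^{-l'}\Big)=12^{-l}\exp(-4l)\ge1000^{-l}.$$
This proves the claim.

Enumerate effectively the pairs $(W_i,\mathcal F_i)$ with $\mathcal F_i$ sparse, repeating each pair infinitely often. Let $q_i\ge q_0$ be the least prime for which $\Theta_i=\Theta(W_i,q_i)$ satisfies the inequalities in (a). By exhaustive search, color $\Theta_i$ so as to avoid $\mathcal F_i$. Refine the labelling from (a) by recording the color as well. The refined labelling still has the properties in (a). Now (b) and (c) give $\Theta_i\subset\Lambda\subset\Gamma$. Assertion (2) is clear. Assertion (1) holds because an inclusion of finitely generated groups is a coarse embedding.

For (3), choose $c>0$ so that the ball of radius $cl$ in $\Gamma$ has at most $2^l$ elements for all $l\ge1$. Given $r$, consider the reduced paths of length $1\le l\le r$, in graphs $\Theta_i$ of girth greater than $10r$, whose endpoints are at distance at most $cl$ in $\Gamma$. Let $\mathcal F$ be the set of their color words.

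Each such path is the unique geodesic between its endpoints in $\Theta_i$, and hence, by (b), in the Cayley graph of $\Lambda$. Its label is therefore determined by the element of $\Gamma$ that it represents. So $\mathcal F$ is sparse. A graph of girth greater than $10r$ associated with the pair $(\text{point},\mathcal F)$ contains no such path, which proves (3). ∎

For each $n\ge4$, the Davis reflection trick [Da, Chapter 11] gives a closed aspherical PL $n$-manifold $M$ whose fundamental group retracts onto $\Gamma$. These manifolds and the complex $B\Gamma$ are the examples in Theorem 1.

## §4 Cohomology classes of degree at least three

In this section $X$ is any proper metric space into which $\Gamma$ coarsely embeds. A *copy* of $\Theta_i$ is the composition of $\iota_i$ with a left translation of $\Gamma$ and this embedding. All copies satisfy Proposition 3.1(1) with a common $L$ and $R$. Each $\Theta_i$ has copies outside any given bounded set. We give cubes the maximum metric.

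**Lemma 4.1.** *For every $N$ there is $C_N$ with the following property. Given $\eta>0$ and a bounded set $B\subset X$, there are a compact set $Z\subset X\setminus B$ and an $\eta$-Lipschitz map $\pi:X\to I^N$, equal to $0$ off $Z$, for which the following holds.*

*If $h:Z\to\mathbf R^t$ satisfies $|h(x)-h(x')|\le\theta$ whenever $d(x,x')\le L$, then there is a continuous map $\hat h:I^N\to\mathbf R^t$ such that each $y\in I^N$ admits $x\in Z$ with*
$$|\pi(x)-y|\le2\eta,\qquad|h(x)-\hat h(y)|\le C_N\theta.$$

*Proof.* Choose an integer $l\ge\max\{1,R(1/\eta)\}/\eta$. Join two points of the grid $\{0,1/l,\dots,1\}^N$ when their distance is $1/l$. Replace each grid point by a path having one vertex for each incident edge. This gives a connected graph $W$ of degree at most 3, in which vertices coming from adjacent grid points are at distance at most $2\cdot3^N$.

Take $\Theta=\Theta_i$ with $W_i=W$. Let $\rho=(\rho_1,\dots,\rho_N)$ send each vertex of $\Theta$ to the underlying grid point. It changes by at most $1/l$ along an edge. Choose a copy $\iota$ of $\Theta$ whose closed $1/\eta$-neighborhood $Z$ misses $B$, and put
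$$\pi_s(x)=\max\Big\{0,\ \max_v\big(\rho_s(v)-\eta\,d(x,\iota v)\big)\Big\}.$$
The map $\pi$ is $\eta$-Lipschitz and vanishes off $Z$. At $x=\iota v_0$, a vertex $v$ contributes a nonnegative term only if $d(v,v_0)\le R(1/\eta)$. Hence $|\pi(\iota v_0)-\rho(v_0)|\le\eta$.

Given $h$, let $m(w)$ be the mean of $h\iota$ on the fiber over $w\in W$. Adjacent fibers are joined by a perfect matching, so $m$ changes by at most $\theta$ along each edge of $W$. By (3.1), the fiber over $w$ contains a vertex $v_w$ with $|h(\iota v_w)-m(w)|\le C_0\theta$.

For each grid point choose one corresponding vertex $w$, and give $\hat h$ the value $m(w)$ there. Extend $\hat h$ multilinearly over the small cubes. Given $y$, let $w$ be the vertex chosen for a corner of a small cube containing $y$. Then $x=\iota v_w$ satisfies the required inequalities with $C_N=C_0+2\cdot3^N$. ∎

Call a sequence of nonempty compact sets $Z_i\subset X$ and maps $f_i:X\to K$ *dispersed* if

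- $d(Z_i,Z_{i'})\ge i$ for $i'<i$;
- $f_i=*$ off $Z_i$;
- $\sup_x\operatorname{diam}f_i(B_r(x))\to0$ as $i\to\infty$, for each $r$.

For $J\subset\mathbf N$, the map equal to $f_i$ on $Z_i$ for $i\in J$, and to $*$ elsewhere, is continuous and has decaying variation. So it extends to $F_J:\bar X\to K$. Let $Z_J$ be the closure of $\bigcup_{i\in J}Z_i$ in $\bar X$.

**Lemma 4.2.** *Let $(Z_i,f_i)$ be dispersed, and let $z$ be a cohomology class of positive degree on $K$.*

1. *If $F_J^*z$ vanishes on $Z_J$, then there are a map $h:\bar X\to\mathbf R^t$ and a compact polyhedral neighborhood $E$ of $(F_J,h)(Z_J)$ in $K\times\mathbf R^t$ on which $z$ vanishes.*
2. *If there are infinitely many disjoint sets $J$ for which $F_J^*z$ is nonzero on $Z_J$, then there are uncountably many distinct classes of the form $F_S^*z$, $S\subset\mathbf N$.*

*Proof.* The space $Z_J$ is the inverse limit of its images under the maps $(F_J,h)$, where $h$ runs over finite tuples of continuous functions on $\bar X$. Each image is the intersection of its compact polyhedral neighborhoods. Continuity of Čech cohomology gives (1).

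For (2), let $S$ run over the unions of the given sets. The restriction of $F_S^*z$ to $Z_J$ is nonzero exactly when $J\subset S$. ∎

**Theorem 4.3.** *If $\Gamma$ coarsely embeds in a proper metric space $X$, then $\check H^k(\bar X;\mathbf Z_p)$ is uncountable for every prime $p$ and every $k\ge3$. Moreover, $\check H^3(\bar X;G)\ne0$ for every abelian group $G\ne0$.*

*Proof.* Take $A$, $K$ and $g_j$ as in §2. Choose a sequence $(j_i)$ and a partition of $\mathbf N$ into infinitely many sets $J$, so that on each $J$ the sequence takes every positive integer value infinitely often. Choose $\eta_i$ so small that $g_{j_i}$ sends sets of diameter at most $2i\eta_i$ to sets of diameter at most $1/i$. Applying Lemma 4.1 successively with $N=N_{j_i}$ and $\eta=\eta_i$, we obtain a dispersed sequence $(Z_i,\,g_{j_i}\pi_i)$.

Let $w$ be detected and put $z=\sigma w\bmod p^e$. We claim that $F_J^*z$ is nonzero on $Z_J$ for each $J$ in the partition. If not, take $h$ and $E$ from Lemma 4.2. Since $h$ has decaying variation, it satisfies the hypothesis of Lemma 4.1 on $Z_i$ with $\theta_i\to0$.

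Fix $j$, and let $i\to\infty$ in $J$ with $j_i=j$. For each $y\in I^{N_j}$ there is $x\in Z_i$ with
$$d(F_J(x),g_j(y))\le1/i,\qquad|h(x)-\hat h_i(y)|\le C_{N_j}\theta_i.$$
As $E$ is a neighborhood of the compact set $(F_J,h)(Z_J)$, the map $(g_j,\hat h_i)$ takes values in $E$ for large $i$. Thus every $g_j$ lifts to $E$. This contradicts Proposition 2.2 and proves the claim.

For odd $k$, take $A=S^{k-1}$ and apply Lemma 4.2(2). For even $k$, take $A$ and $z'$ from Lemma 2.3. Then $P^1\beta F_J^*z'=F_J^*z$, so $F_J^*z'$ is nonzero on $Z_J$, and Lemma 4.2(2) applies again.

Finally, take $A=S^2$. The map $F_J$ does not depend on $p^e$ or $w$, so $F_J^*$ is injective on $H^3(S^3;\mathbf Z_{p^e})$ for every prime power. Suppose that it killed a nonzero element $g\in G=H^3(S^3;G)$. By compactness of $\bar X$, it would do so with coefficients in some finitely generated subgroup containing $g$. That subgroup has a homomorphism to some $\mathbf Z_{p^e}$ which is nonzero on $g$, a contradiction. ∎

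## §5 Cohomology classes of degree two

Now let $X$ be the universal cover of $B\Gamma$ or of one of the manifolds $M$, with a lifted path metric. Since $\Gamma$ is a retract of the deck group, its orbit map is a bi-Lipschitz embedding. So Proposition 3.1(3) holds for copies in $X$, with a new constant $c$. We extend each copy over the edges by paths of length at most $L$.

In this section $A=S^1=\mathbf R/\mathbf Z$ and $K=S^2$, and $z$ is the generator of $H^2(S^2,*;\mathbf Z_p)$. We take the map $\lambda$ of §2 to be Lipschitz. The cone on a graph $\Theta$ is denoted by $C\Theta$.

**Lemma 5.1.** *There is $C$ such that for every integer $s\ge1$ some graph $\Theta=\Omega_q$, $q\geq q_0$, has the following property. For every $\alpha\in H^1(\Theta;\mathbf Z_p)$ there are a copy $\iota$ of $\Theta$, an extension $\hat\iota:C\Theta\to X$, and a $C/s$-Lipschitz map $f:X\to S^2$, equal to $*$ on $\iota(\Theta)$ and outside a compact set, with*
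$$(f\hat\iota)^*z=\pm\delta\alpha\in H^2(C\Theta,\Theta;\mathbf Z_p).$$

*Proof.* We write $\alpha$ as a sum of slowly varying classes, and cancel these one at a time in concentric shells around the graph.

Orient the edges. By greedy coloring there is $B=B(s,p)$ such that, on any 4-regular graph, a cochain with values in $\{0,\dots,p-1\}$ is a sum $\beta_1+\dots+\beta_B$ of characteristic cochains of sets of edges at mutual distance greater than $2s$. Put
$$\rho=Bs+L,\qquad r=\max\{s,R(10\rho)\}.$$
Take $\Theta$ from Proposition 3.1(3), with vertex set $V$, and a copy $\iota$. Decompose a representative of $\alpha$ as above.

Each class $[\beta_b]$ is represented by a $1/s$-Lipschitz map $\psi_b:\Theta\to\mathbf R/\mathbf Z$. Indeed, the $s$-neighborhood of an edge in the support is a tree, which the edge divides into two halves. Consider the function equal to $\frac12(1-t/s)$ on the initial half and to $-\frac12(1-t/s)$ on the terminal half, where $t$ is the distance to the edge, and to $0$ elsewhere. Adding the coboundaries of these functions to $\beta_b$ gives a real cochain bounded by $1/s$. Integrating it gives $\psi_b$.

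We extend $\psi_b$ to $U=\{x:d(x,\iota V)\le\rho\}$. For $x_0\in U$, let $T$ be the set of vertices $v$ with $d(x_0,\iota v)\le5\rho$. It has diameter at most $r$ in $\Theta$, so the geodesics between its points form a tree. On this tree $\psi_b$ has a real lift $\tilde\psi_b$, unique up to an integer. With $\kappa=1/(cs)$, Proposition 3.1(3) gives
$$|\tilde\psi_b(u)-\tilde\psi_b(v)|\le\kappa\,d(\iota u,\iota v)\qquad(u,v\in T).$$
For $x\in U\cap B_\rho(x_0)$, put
$$\phi_b(x)=\min_{v\in T}\big(\tilde\psi_b(v)+2\kappa\,d(x,\iota v)\big)\pmod 1.$$
Comparison with a vertex nearest to $x$ shows that any minimizing $v$ satisfies $d(x,\iota v)\le3d(x,\iota V)\le3\rho$. Hence $\phi_b(x)$ does not depend on $x_0$, and $\phi_b:U\to S^1$ is locally $2\kappa$-Lipschitz. Along the image of an edge $uv$, the formula with $x_0=\iota u$ gives a real lift running from $\tilde\psi_b(u)$ to $\tilde\psi_b(v)$. So $\phi_b\iota$ represents $[\beta_b]$.

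Let $\tau(x)$ be $(d(x,\iota V)-L)/s$, truncated to $[0,B]$. For $x\in U$ with $b-1\le\tau(x)\le b$, define
$$f(x)=\lambda\big(\phi_b(x),\,\tau(x)-b+1\big),$$
and put $f=*$ off $U$. Since $X$ is geodesic, $f$ is $C/s$-Lipschitz, where $C$ depends only on $c$ and $\lambda$.

The functions $\phi_1,\dots,\phi_B,\tau$ define a map from $X$ to the cone on $(S^1)^B$, with apex at $\tau=B$. This map takes $\iota(\Theta)$ into the base, and $f$ is its composition with the map induced by $G_B$. Since $X$ is simply connected, an extension $\hat\iota$ exists. By (2.1), $(f\hat\iota)^*z=\pm\delta\sum_b[\beta_b]=\pm\delta\alpha$. ∎

**Theorem 5.2.** *The group $\check H^2(\bar X;\mathbf Z_p)$ is uncountable for every prime $p$.*

*Proof.* A connected 4-regular graph with $m$ edges has $p^{m/2+1}$ classes in $H^1(\,\cdot\,;\mathbf Z_p)$. The number of cochains supported on at most $m/100$ edges is at most $2^{0.09m}p^{0.01m}\le p^{m/10}$. So some class has no representative with support that small.

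Apply Lemma 5.1 with $s=i$ and such a class $\alpha_i$. Let $Z_i$ be a compact set containing the image of $\hat\iota_i$ and the support of $f_i$. After translating these data by elements of $\Gamma$, we may assume that $(Z_i,f_i)$ is dispersed. By Lemma 4.2(2), it suffices to show that $F_J^*z$ is nonzero on $Z_J$ for every infinite $J$.

Suppose not. Take $h$ and $E$ from Lemma 4.2(1), and $u\in H^1(E_0;\mathbf Z_p)$ from (2.2). For $i\in J$, the map $(F_J,h)\hat\iota_i$ sends the pair $(C\Theta,\Theta)$ to $(E,E_0)$. The coboundary $H^1(\Theta)\to H^2(C\Theta,\Theta)$ is injective, so $\alpha_i=\pm(h\iota_i)^*u$.

Choose $\epsilon>0$ so that $u$ vanishes on every subset of $E_0$ of diameter at most $4\epsilon$. The map $h\iota_i$ sends edges to sets of diameter at most $\theta_i$, where $\theta_i\to0$. By (3.1), it sends all but a fraction $(C_0\theta_i/\epsilon)^2$ of the vertices to within $\epsilon$ of its mean. For large $i$, the class $\alpha_i$ therefore vanishes on the subgraph spanned by these vertices. So it has a representative supported on a fraction of the edges that tends to $0$. This contradicts the choice of $\alpha_i$. ∎

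Theorems 4.3 and 5.2 together give Theorem 1.

## §6 Asymptotic dimension and mod $p$ acyclicity

Let $\Gamma$ now be any group for which $B\Gamma$ is a finite simplicial complex of dimension $n\ge1$, and put $X=E\Gamma$. We lower the asymptotic dimension one step at a time by obstruction theory with bounded cochains, following the scheme of [Dr, §3]. The required bounds come from rounding real cochains to integral ones, an idea also used in [CDMW].

The auxiliary simplicial complexes below carry the $\ell^1$-metric in barycentric coordinates. A map between such complexes that is $\mu$-Lipschitz on simplices, with $\mu\ge1$, is $2\mu$-Lipschitz. Indeed, if $x$ and $y$ have overlapping supports, the normalization of $\min(x,y)$ lies in a common face and is within $\|x-y\|$ of both points. Otherwise $\|x-y\|=2$.

A map to a complex is *cobounded* if the preimages of open vertex stars have uniformly bounded diameters. A family of spaces has $\operatorname{asdim}\le d$ if and only if, for every $\epsilon>0$, its members have $\epsilon$-Lipschitz maps to complexes of dimension at most $d$ that are cobounded with a common bound [BD].

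For $d\ge2$, identify $\partial\Delta^d$ with $S^{d-1}$ by a fixed bi-Lipschitz map, and let $\omega$ be the volume form of total mass 1. A map $h:P\to S^{d-1}$ that is Lipschitz on each simplex defines a real $(d-1)$-cocycle $v_h(\sigma)=\int_\sigma h^*\omega$.

**Lemma 6.1.** *For all $d\ge2$ and $\lambda$ there is $\mu$ with the following property. Let $Q\subset P$ be complexes of dimension at most $d$. Let $h:P\to S^{d-1}$ be Lipschitz on each simplex and $\lambda$-Lipschitz on the simplices of $Q$. Suppose that $\|v_h-\delta b\|_\infty\le\lambda$ for a real cochain $b$ vanishing on $Q$. Then $h|_Q$ has an extension $P\to S^{d-1}$ that is $\mu$-Lipschitz on simplices.*

*Proof.* In this proof, "bounded" means bounded in terms of $d$ and $\lambda$. A null-homotopic map $\partial\Delta^i\to S^{d-1}$, $i\le d$, with bounded Lipschitz constant has an extension with bounded Lipschitz constant. This follows from the Arzelà–Ascoli theorem, since nearby maps are joined by geodesic homotopies.

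As $S^{d-1}$ is $(d-2)$-connected, $h|_Q$ therefore extends to a map $h_0$ on $Q\cup P^{(d-1)}$ with bounded Lipschitz constants. By the same connectivity, there is a homotopy $H$ between $h$ and $h_0$ on $Q\cup P^{(d-2)}$, stationary on $Q$ and Lipschitz on each prism. Put $e(\tau)=\pm\int_{\tau\times I}H^*\omega$. With the appropriate sign,
$$k=v_h-v_{h_0}-\delta e$$
assigns to $\sigma$ the degree of a map $\partial(\sigma\times I)\to S^{d-1}$. So $k$ is integral.

Write $e-b$ as the sum of its integer part and its fractional part. The integral cochain
$$k'=k+\delta\lfloor e-b\rfloor=(v_h-\delta b)-v_{h_0}-\delta\{e-b\}$$
is bounded and vanishes on $Q$. Change $h_0$ inside each $(d-1)$-simplex $\sigma$ not in $Q$ by adding a sphere of degree $k'(\sigma)$. The resulting map $h_1$ has bounded Lipschitz constants, and $v_{h_1}=v_{h_0}+k'$ differs from $v_h$ by a coboundary. Hence $h_1$ has degree zero on the boundary of every $d$-simplex, and it extends with bounded Lipschitz constants. ∎

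The next lemma is needed only for the last assertion of Theorem 3. It uses the Komlós theorem of Guo, Fang and Lu [GFL] (see also [KL]): *any finite family of real vectors of Euclidean norm at most 1 has a signed sum of sup norm at most $3\sqrt{2\pi}$.*

**Lemma 6.2.** *Suppose that $b_n^{(2)}(\Gamma)=0$. For every $\kappa>0$ there is $R$ such that each finitely supported real $n$-cochain $v$ on $X$ can be written as $v=k+v'+\delta a$, where $k$ is integral, $\|v'\|_\infty\le\kappa$, and $k,v',a$ are supported within $R$ of the support of $v$.*

*Proof.* The hypothesis says that coboundaries of finitely supported cochains are dense among the $\ell^2$ $n$-cochains. For each $n$-simplex $\tau$ choose, equivariantly, a finitely supported $a_\tau$ such that $s_\tau=\tau^*-\delta a_\tau$ has $\ell^2$-norm at most $\kappa/10$.

Approximate the nonzero values $v(\tau)$ by dyadic rationals, and remove their binary digits, starting from the last. At the $l$-th digit, we change each odd multiple of $2^{-l}$ by $\pm2^{-l}$, with signs supplied by the Komlós theorem for the corresponding vectors $s_\tau$. This changes $\sum v(\tau)s_\tau$ by at most $0.8\,\kappa\,2^{-l}$ in sup norm. If the initial approximation is close enough, we obtain integers $k(\tau)$ such that
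$$v'=\sum_\tau(v(\tau)-k(\tau))\,s_\tau$$
has sup norm at most $\kappa$. Put $a=\sum_\tau(v(\tau)-k(\tau))\,a_\tau$. ∎

**Theorem 6.3.** *A family of subsets of $X$ with finite asymptotic dimension has asymptotic dimension at most $n+1$. If $\operatorname{asdim}X<\infty$ and $b_n^{(2)}(\Gamma)=0$, then $\operatorname{asdim}X\le n$.*

*Proof.* Suppose that the family has $\operatorname{asdim}\le d$. We lower the bound to $d-1$ in two cases:

- (i) $d\ge n+2$;
- (ii) $d=n+1$, the family is $\{X\}$, and $b_n^{(2)}(\Gamma)=0$.

All the constants we choose are independent of the member $Y$ of the family.

*A map from the nerve back to $X$.* Fix $\epsilon>0$ and a cobounded $\epsilon$-Lipschitz map $\phi:Y\to P$ with $\dim P\le d$. We may assume that $P$ is the smallest subcomplex containing $\phi(Y)$. Assign to each vertex of $P$ an element of $\Gamma$ that moves the basepoint uniformly close to the preimage of its open star.

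Since $X$ is contractible, there is an equivariant cellular map, Lipschitz on each cell, from the homogeneous bar complex of $\Gamma$ to $X$. After ordering the vertices of $P$, we obtain a cellular map $\gamma:P\to X$. Only finitely many orbits of cells of the bar complex occur. So there is $L\geq1$ such that:

- $\gamma$ is $L$-Lipschitz on simplices, and each cellular chain $\gamma_\#\sigma$ has $\ell^1$-norm at most $L$;
- $\gamma(P)$ lies within $L$ of $Y$;
- $d(\gamma\phi(y),y)\le L$ for $y\in Y$.

Let $Z$ be the smallest subcomplex of $X$ containing the $L$-neighborhood of $Y$. Choose a cobounded $\eta$-Lipschitz map $\psi:Z\to N$ with $\dim N\le d$, where $\eta$ is small, and put $g=\psi\gamma$.

*Radial projection.* Put $c=1/(20(d+1))$. We take $\eta$ so small that $\psi$ and $g$ send simplices to sets of diameter less than $c$, and that $L\eta\le1$. Since $n<d$, the set $\psi(Z)$ has measure zero in each $d$-simplex $\Delta$ of $N$. Choose $q_\Delta\in\Delta\setminus\psi(Z)$ with all barycentric coordinates at least $10c$. Write $B_\Delta(t)$ for the closed ball of radius $t$ about $q_\Delta$ in $N$. For $t\le6c$, it lies in the interior of $\Delta$.

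Let $r$ be the radial retraction from the points $q_\Delta$ onto $N^{(d-1)}$. Outside the balls $B_\Delta(c)$, it is $\lambda$-Lipschitz, where $\lambda\ge2$ depends only on $d$. Put $f=r\psi$ and $h=f\gamma$. These maps are Lipschitz on each simplex.

Let $P_\Delta$ consist of the simplices of $P$ that $g$ maps into $B_\Delta(5c)$. Let $Q_\Delta\subset P_\Delta$ consist of those whose images miss $B_\Delta(3c)$. The subcomplexes $P_\Delta$ are disjoint, and $h(P_\Delta)\subset\partial\Delta$. A simplex outside $P_\Delta$ can meet it only in $Q_\Delta$. The map $h$ is $\lambda$-Lipschitz on the simplices of $Q_\Delta$ and on the simplices belonging to no $P_\Delta$.

*The volume cocycle.* We check the remaining hypothesis of Lemma 6.1 on $(P_\Delta,Q_\Delta)$. In case (i), $h$ factors through a complex of dimension $n<d-1$ by maps that are Lipschitz on simplices. Hence $v_h=0$, and we take $b=0$.

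In case (ii), put $\kappa=1/L$ and take $R$ from Lemma 6.2. Neither depends on $\eta$. On the simplices of $X$ that $\psi$ maps into $B_\Delta(6c)$, write $v_f=v_1+v_2$, where $v_1$ is the part on the simplices whose images meet $B_\Delta(c)$. The cochain $v_1$ has finite support, so $v_1=k+v'+\delta a$ as in Lemma 6.2. If $\eta$ is small enough, then $\|v_2\|_\infty\le\kappa$, and $\psi$ maps the supports of $k,v',a$ into $B_\Delta(2c)$.

Change $f$ inside each $n$-simplex $\tau$ with $k(\tau)\neq0$ by adding a sphere of degree $-k(\tau)$ in $\partial\Delta$, and again put $h=f\gamma$. This does not change $h$ on $Q_\Delta$ or outside $P_\Delta$. The cochain $b=\gamma^\#a$ vanishes on $Q_\Delta$, and
$$\|v_h-\delta b\|_\infty=\|\gamma^\#(v_2+v')\|_\infty\le2\kappa L=2.$$

*Conclusion.* In both cases, Lemma 6.1 lets us replace $h$ on each $P_\Delta$, relative to $Q_\Delta$. We obtain $h':P\to N^{(d-1)}$ which is $\mu$-Lipschitz on simplices, where $\mu$ depends only on $d$. Thus $h'\phi$ is $2\mu\epsilon$-Lipschitz.

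Each point $h'(x)$ lies in the smallest simplex containing $g(x)$. So the preimage of an open vertex star under $h'\phi$ lies within $L$ of its preimage under $\psi$, and $h'\phi$ is cobounded. Since $\epsilon$ was arbitrary, the family has $\operatorname{asdim}\le d-1$. ∎

Recall from [GTY] that a family $\mathcal Y$ of metric spaces *weakly decomposes* over a class $\mathfrak C$ of families if there is $k$ with the following property. For every $r$ there is $\mathcal Y_r\in\mathfrak C$ such that each member of $\mathcal Y$ is a union of $k+1$ sets, each an $r$-disjoint union of members of $\mathcal Y_r$. The families of *weak finite decomposition complexity* form the smallest class that contains the uniformly bounded families and is closed under weak decomposition.

*Proof of Theorems 2 and 3.* We show by transfinite induction that every family of subsets of $X$ with weak finite decomposition complexity has $\operatorname{asdim}\le n+1$. This is clear for uniformly bounded families.

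Suppose that $\mathcal Y$ decomposes as above, over families $\mathcal Y_r$ of subsets of $X$ with $\operatorname{asdim}\le n+1$. Then each member of $\mathcal Y$ is covered by $(k+1)(n+2)$ uniformly bounded $r$-disjoint families. This number does not depend on $r$, so $\mathcal Y$ has finite asymptotic dimension. Theorem 6.3 lowers the bound to $n+1$ and completes the induction.

Together with the second assertion of Theorem 6.3, this proves Theorem 3. Theorem 2 now follows from the acyclicity theorem [DFW, Theorem 3.7]. ∎

**Corollary 6.4.** *The fundamental group of a closed aspherical $n$-manifold has asymptotic dimension $n$ or $\infty$. The mapping class group of a closed orientable surface of genus $g\ge3$ has asymptotic dimension $4g-5$.*

*Proof.* When $B\Gamma$ is finite, $\operatorname{cd}\Gamma\le\operatorname{asdim}\Gamma$ [Dr]. A closed aspherical $n$-manifold, $n\geq1$, is homotopy equivalent to a finite $n$-complex, and $b_n^{(2)}=b_0^{(2)}=0$ by Poincaré duality. So Theorem 3 gives the first assertion.

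A torsion-free subgroup of finite index in the mapping class group has cohomological dimension $4g-5$ and a finite classifying space of that dimension [Ha]. Its asymptotic dimension is finite [BBF]. Its $\ell^2$-Betti numbers vanish outside degree $3g-3<4g-5$ [Ki, Appendix D]. Theorem 3 applies again. ∎
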